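\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
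\newcommand{\nz}[1]{\lVert #1\rVert_{\Z}}

\title{Entropy, Random Walks, and Gallagher's Theorem on Fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a complete analogue of Gallagher's Theorem in multiplicative Diophantine approximation for every self-similar measure on the plane which is not supported on a line. The same holds in $\R^d$ when the rotation parts of the similarities generate a virtually abelian group. We make no assumption on dimension, overlaps or rationality.

The main ingredient is an effective equidistribution theorem for fractal measures which covers the whole positive cone of the diagonal group, including its walls. Its proof rests on the almost monotonicity of entropy at a fixed scale along the associated random walk, and uses no sum-product or discretized projection theorem.
\end{abstract}

\maketitle

\section{Introduction}

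Write $\nz{y}$ for the distance from $y$ to the nearest integer point. For $\psi:\N\to\R_+$, let $W^\times(\psi)$ be the set of $x\in\R^d$ such that
\[
\nz{qx_1}\cdots\nz{qx_d}<\psi(q)\qquad\text{for infinitely many } q\in\N.
\]
Littlewood's conjecture predicts that $W^\times(\psi)=\R^2$ when $d=2$ and $\psi(q)=\e/q$. Its metric counterpart is Gallagher's Theorem \cite{Gal}: for non-increasing $\psi$, the set $W^\times(\psi)$ has zero or full Lebesgue measure according as $\sum_q\psi(q)(\log q)^{d-1}$ converges or diverges. The case $d=1$ is Khintchine's Theorem.

Mahler \cite{Mah} asked how well points of Cantor's set can be approximated by rationals, and Kleinbock, Lindenstrauss and Weiss \cite{KLW} asked for Khintchine's Theorem on fractals. Khalil and Luethi \cite{KL} obtained it for rational self-similar measures of large dimension. B\'enard, He and Zhang \cite{BHZ1,BHZ2} then obtained it for all irreducible self-similar measures. The multiplicative problem is among the goals set out in \cite[Section 1.3]{KL}.

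\begin{question}\label{q:main}
Does Gallagher's Theorem hold for self-similar measures which are not supported on a hyperplane?
\end{question}

Khintchine's Theorem involves a single diagonal flow, and that flow respects self-similarity. A product, however, can be small with its factors in any proportion. Question~\ref{q:main} therefore involves every direction in the positive cone of the diagonal group, up to its walls.

\subsection{Statement of the results}
Let $f_i(x)=\rho_iO_ix+b_i$ be finitely many similarities, with $0<\rho_i<1$ and $O_i$ orthogonal. Given a positive probability vector $(p_i)$, the associated self-similar measure is the probability measure satisfying $\mu=\sum p_i(f_i)_*\mu$. It is \textbf{irreducible} if it is not supported on a hyperplane.

We call a measure on $\R^d$ \textbf{admissible} if it is an invertible affine image of a product of one or more irreducible self-similar measures, for each of which the $O_i$ generate a virtually abelian group. This last condition is automatic in dimensions one and two. It also holds for missing digit measures in every dimension.

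\begin{theoremAlph}\label{thm:A}
Let $d\geq2$, let $\mu$ be an admissible measure on $\R^d$, and let $\psi:\N\to\R_+$ be non-increasing. Then
\[
\mu(W^\times(\psi))=\begin{cases}
0&\text{if }\sum_{q\geq1}\psi(q)(\log q)^{d-1}<\infty,\\
1&\text{if }\sum_{q\geq1}\psi(q)(\log q)^{d-1}=\infty.
\end{cases}
\]
\end{theoremAlph}

In particular, Question~\ref{q:main} has a positive answer in the plane. For instance, almost every point of the square of the middle-third Cantor set, the Sierpi\'nski gasket or the Koch curve satisfies
\[
\liminf_{q\to\infty}\,q(\log q)^2\nz{qx_1}\nz{qx_2}=0,
\]
and the exponent $2$ cannot be increased.

We deduce Theorem~\ref{thm:A} from a dynamical statement. For $t,y\in\R^n$, put $|t|=\sum t_i$ and
\[
a(t)=\mathrm{diag}(e^{t_1},\dots,e^{t_n},e^{-|t|}),\qquad u(y)=\begin{pmatrix}\mathrm{Id}_n&y\\0&1\end{pmatrix}.
\]
Let $X_n$ be the space of unimodular lattices in $\R^{n+1}$. Let $\widehat X_n$ be the space of pairs $(\Lambda,\theta)$, where $\Lambda\in X_n$ and $\theta:\Lambda\to\R/\Z$ is a homomorphism. We identify such a pair with the lattice
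\[
\{(\xi,v):v\in\Lambda,\ \xi\equiv\theta(v)\}\subset\R^{n+2},
\]
whose coordinates are indexed by $0,\dots,n+1$. Then $\widehat X_n$ is the orbit of $\Z^{n+2}$ under the stabilizer of $e_0$.

Fix $1\leq n\leq d$ and $k\in\Z^d$ with $k_1=\dots=k_n=0$. We treat two cases together.
\begin{itemize}
\item If $k=0$, put $X=X_n$ and $\Pi x=(x_1,\dots,x_n)$.
\item If $k\neq0$, put $X=\widehat X_n$ and $\Pi x=(k\cdot x,x_1,\dots,x_n)$, and write $a(t)$ for $a(0,t_1,\dots,t_n)$.
\end{itemize}
In both cases $X=L/\Gamma$ carries an invariant probability measure $m_X$. We denote by $\Scal(f)$ the $C^l$ norm of $f$, for a large $l$ depending only on $d$.

\begin{theoremAlph}\label{thm:B}
Let $\mu$ be admissible and $0<\delta\leq1$. There is $c>0$ such that, whenever $T=t_1\geq\dots\geq t_n\geq\delta T$ and $\|k\|\leq e^{cT}$, every $f\in C^l(X)$ satisfies
\[
\int f\big(a(t)u(\Pi x)\Gamma\big)\,d\mu(x)=\int f\,dm_X+O\big(\Scal(f)e^{-cT}\big).
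\]
\end{theoremAlph}

The case $n=d$ covers the interior of the cone, and the cases $n<d$ cover its walls. The exponent $c$ comes from an argument by contradiction, and we do not compute it.

\begin{remark}
For $d\geq3$, we do not treat rotation groups which fail to be virtually abelian. The hypothesis enters only through property (P2) in Section~\ref{sec:cyl}.
\end{remark}

\subsection{Related work}
For friendly measures, \cite{KLW} shows that $W^\times(\psi)$ is null when $\psi(q)=q^{-1-\e}$; see also \cite{DFSU}. Chow and Yu \cite{CYu} used Fourier analysis to prove Gallagher's Theorem for products of missing digit measures of large Fourier $\ell^1$-dimension. For lines and manifolds, see \cite{CYa,BDY}.

The case $n=d$, $t_1=\dots=t_d$ of Theorem~\ref{thm:B} is due to B\'enard, He and Zhang, who allow arbitrary rotations and basepoints. Our argument gives a different proof of that case for admissible measures. For unequal weights, Khalil, Luethi and Weiss \cite{KLW2} proved equidistribution without a rate for rational carpets. Aggarwal and Gorodnik \cite{AG} obtained a rate, and a weighted Khintchine theorem, for products of self-similar measures with a common contraction ratio. Zhang \cite{Zha} studies effective equidistribution for self-affine measures of product type.

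\subsection{Outline of the proof}
Following Simmons and Weiss \cite{SW}, we view $a(t)u(\Pi x)\Gamma$ as the endpoint of a random walk driven by the digits of $x$. When the weights are unequal, the late steps of this walk essentially lie in a proper subgroup of $L$.

In Section~\ref{sec:mono}, we show that the entropy of the walk at a fixed scale is almost non-decreasing in time. One step satisfies an entropy form of the subcritical projection estimates of B\'enard and He \cite{BH1,BH2}. That estimate mixes neighbouring scales, but it does so with mean zero. After averaging over scales, the loss is of second order and can be summed over many steps.

The same inequality shows that the entropy grows by the amount of information which the position carries about the last step. Since entropy is bounded, this information is small at some time. In Section~\ref{sec:smooth}, we deduce that the walk is then nearly uniform along the unstable direction. Here we use the inequality of Kaimanovich and Vershik \cite{KV} and the growth of entropy under repeated convolution, as in \cite{LMP,Hoc}. Equidistribution for Lebesgue measure \cite{Str,Kim} now gives nearly full entropy at that time. Monotonicity carries it to the end of the walk, where mixing finishes the proof, as in \cite{BHZ1}.

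Entropy estimates alone would give only qualitative convergence. We obtain a rate by running the argument conditionally on an arbitrary event of subexponential probability. Theorem~\ref{thm:A} is deduced in Sections~\ref{sec:conv} and~\ref{sec:div}.

\section{Preliminaries}

Implicit constants may depend on $\mu$, $d$ and $\delta$.

\subsection{Cylinders}\label{sec:cyl}
Let $(\Omega,\P)$ be the product of the Bernoulli spaces coding the factors of $\mu$, so that the coded point $x=x(\omega)$ has law $\mu$. For $r\geq0$, let $\omega^r$ record, in each factor, the shortest prefix whose contraction ratio is at most $e^{-r}$. The level sets of $\omega^r$ are the \textbf{cylinders} of depth $r$. We use the following two properties.

\begin{itemize}
\item[(P1)] We have $x=x^r+A_rx'$, where $x^r\in\R^d$ and the matrix $A_r$ are functions of $\omega^r$, and $x'$ has law $\mu$ and is independent of $\omega^r$. The singular values of $A_r$ are $\asymp e^{-r}$. For $r'>r$, let $w$ be the word extending $\omega^r$ to $\omega^{r'}$. Its conditional law depends only on $A_r$, and $x^{r'}-x^r$ is a function of $(A_r,w)$.
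\item[(P2)] The matrix $A_r$ takes at most $(2+r)^{O(1)}$ values.
\end{itemize}
Property (P2) holds because the words have length $O(r)$ and finitely generated virtually abelian groups have polynomial growth. Admissibility is preserved when the coordinates are permuted.

\begin{lem}\label{lem:good}
There is $\gamma>0$ such that, for every affine function $\varphi$, every cylinder $C$ and every $\e>0$,
\[
\P\big(|\varphi(x)|<\e\,\textstyle\sup_C|\varphi|\ \big|\ C\big)\ll\e^\gamma.
\]
\end{lem}

\begin{proof}
Let $C$ have depth $r$. The support of $\mu$ is compact and lies in no hyperplane, so
\[
\sup_C|\varphi|\asymp|\varphi(x^r)|+e^{-r}\|\nabla\varphi\|.
\]
Hence there are $p,c>0$, independent of $C$ and $\varphi$, with the following properties. Every subcylinder $C'$ of depth $r+p$ has $\sup_{C'}|\varphi|\geq c\sup_C|\varphi|$ and $\P(C'\mid C)\geq c$. On at least one of them, $|\varphi|\geq\frac12\sup_C|\varphi|$ everywhere. Iterating $j$ times, we get $|\varphi(x)|\geq\frac12c^j\sup_C|\varphi|$ outside a set of conditional probability $(1-c)^j$.
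\end{proof}

\subsection{Non-divergence}
Let $\lambda(\Lambda)$ be the length of a shortest non-zero vector of $\Lambda$. For $z=(\Lambda,\theta)$, put $\lambda(z)=\lambda(\Lambda)$. The injectivity radius of $X$ at $z$ is $\gg\lambda(z)^{O(1)}$.

\begin{lem}\label{lem:nondiv}
Let $\Pi'$ be an integer $N\times d$ matrix of rank $N$, and let $t\in\R_{\geq0}^N$. Then, uniformly in $\Pi'$, $t$ and $\e>0$,
\[
\P\big(\lambda(a(t)u(\Pi'x)\Z^{N+1})<\e\big)\ll\e^\gamma .
\]
\end{lem}

\begin{proof}
Give $\Omega$ the ultrametric whose balls are the cylinders of integer depth. It is a Besicovitch space on which $\P$ is doubling. The non-divergence theorem of Kleinbock and Tomanov \cite{KT} applies to such spaces. It yields the stated bound once we know, for every non-zero $w\in\bigwedge^j\Z^{N+1}$, that the function $\|a(t)u(\Pi'x)w\|$ satisfies the inequality of Lemma~\ref{lem:good} on all balls and has supremum $\gg1$ on $\Omega$.

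The coordinates of $a(t)u(\Pi'x)w$ are affine in $x$, which gives the first condition. For the second, we may assume $j\leq N$. Write $w=w'+w''\wedge e_{N+1}$ with $w',w''\in\bigwedge\Z^N$. The component of $u(y)w$ in $\bigwedge^j\R^N$ is $w'+w''\wedge y$. With $y=\Pi'x$, this is a non-zero affine function of $x$ with integer coefficients, and $a(t)$ does not contract it.
\end{proof}

\subsection{Mixing and expanding horospheres}
The group $\SL_{n+1}(\R)$ acts on $L^2_0(X)$ with a spectral gap. For the part orthogonal to $L^2(X_n)$, see \cite[Chapter V]{HT}. Hence, by \cite[Section 3]{KM}, there is $c_0>0$ such that
\begin{equation}\label{eq:mix}
|\langle f\circ g,f\rangle|\ll\|g\|^{-c_0}\Scal(f)^2\qquad\text{whenever }g\in\SL_{n+1}(\R)\text{ and }\int f\,dm_X=0.
\end{equation}

Write $z\in\widehat X_n$ as $(g\Z^{n+1},b)$, where $b\in(\R/\Z)^{n+1}$ lists the values of $\theta$ on the columns of $g$. We may choose $g$ with $\|g\|\ll\lambda(z)^{-n}$. Duality identifies $\widehat X_n$ with the space of affine lattices. The following is a weakened form of the main theorem of Kim \cite{Kim}; the case $n=1$ is due to Str\"ombergsson \cite{Str}.

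\begin{theorem}\label{thm:kim}
There is $0<\kappa_0<1$ such that, for each $0<\kappa\leq\kappa_0$, there are $c,C>0$ with the following property. Suppose that $\tau\geq1$, $\|g\|\leq e^{c\tau}$, and
\begin{equation}\label{eq:dioph}
\nz{qb}\geq e^{-\kappa_0\tau}\qquad\text{for all integers }1\leq q\leq e^{\kappa\tau}.
\end{equation}
Let $f$ be smooth and supported in $\{\lambda\geq\epsilon\}$. Then the average of $f(a(\frac\tau2\one)u(v)z)$ over the ball $\|v\|\leq n$ equals
\[
\int f\,dm_X+O\big(e^{-c\tau}\epsilon^{-C}\Scal(f)\big).
\]
\end{theorem}

Here $\one=(1,\dots,1)$. Taking $f$ independent of $\theta$ and $b$ badly approximable gives the same statement on $X_n$, where we regard \eqref{eq:dioph} as always satisfied. From now on we put
\[
W=n+1,\qquad D=\dim L,\qquad \kappa=\kappa_0/(8W).
\]

\subsection{Entropy at a given scale}
We write $H$ for Shannon entropy and $I$ for mutual information. We say that $U$ \textbf{determines} $U'$ if $H(U'\mid U)=O(1)$. If each of $U_1,U_2$ determines $U$, and together they determine $U'$, then submodularity gives
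\begin{equation}\label{eq:submod}
H(U)+H(U')\leq H(U_1)+H(U_2)+O(1).
\end{equation}

For a random vector $\xi$ and a symmetric convex body $B$, let $H(\xi;B)$ be the entropy of $\xi$ for a tiling by parallelepipeds comparable to $B$. When $B$ is the ball of radius $e^{-m}$, we write $H(\xi;m)$.

Call a symmetric convex body $B\subset\mathfrak l=\mathrm{Lie}(L)$ an \textbf{$m$-box} if it lies between the balls of radii $e^{-2m}$ and $e^{-m}$. The Baker--Campbell--Hausdorff formula gives $\exp(B)\exp(B)\subset\exp(CB)$. Consider the part of $X$ where the injectivity radius is much larger than $e^{-m}$. There, a maximal disjoint family of sets $\exp(B)z_j$ yields a partition $\Pcal_B$ whose cells lie between $\exp(B)z_j$ and $\exp(CB)z_j$. We put $H(z;B)=H(\Pcal_B(z))$, and we use $\Pcal_m$ and $H(z;m)$ for balls.

A set $\exp(CB)z$ meets boundedly many cells. Hence the following hold up to errors $O(1)$.
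\begin{itemize}
\item[(E1)] If $B\subset B'$, then $\Pcal_B$ determines $\Pcal_{B'}$, and $H(z;B)\leq H(z;B')+\log(\mathrm{vol}\,B'/\mathrm{vol}\,B)$. Moreover, $H(z;m)\leq Dm$.
\item[(E2)] We have $H(gz;\Ad(g)B)=H(z;B)$ whenever both sides are defined.
\item[(E3)] Inside a cell of $\Pcal_m$, write $z=\exp(\xi)z_0$. For an $m$-box $B$, the conditional entropies $H(z;B)$ and $H(\xi;B)$ agree.
\end{itemize}

\section{The Random Walk}\label{sec:walk}

Let $t$ and $k$ be as in Theorem~\ref{thm:B}. For $0\leq\sigma\leq T$, define
\[
t_i(\sigma)=\min(\sigma,t_i),\qquad r(\sigma)=\sigma+|t(\sigma)|,\qquad z_\sigma=a(t(\sigma))\,u(\Pi x^{r(\sigma)})\,\Gamma .
\]
For $\sigma<\sigma'$, we have
\begin{equation}\label{eq:step}
z_{\sigma'}=a(t(\sigma')-t(\sigma))\,u(Y)\,z_\sigma,\qquad
Y_i=e^{t_i(\sigma)+|t(\sigma)|}\big(\Pi(x^{r(\sigma')}-x^{r(\sigma)})\big)_i ,
\end{equation}
with the convention $t_0=0$. By (P1),
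\begin{equation}\label{eq:size}
|Y_i|\ll e^{t_i(\sigma)-\sigma}\quad(1\leq i\leq n),\qquad |Y_0|\ll\|k\|e^{-\sigma}.
\end{equation}
The same bounds hold with $x$ in place of $x^{r(\sigma')}$. Hence Lemma~\ref{lem:nondiv} gives $\P(\lambda(z_\sigma)<\e)\ll\e^\gamma$.

The next proposition is the core of the article. It is proved in Section~\ref{sec:equi}.

\begin{prop}\label{prop:main}
For every $\beta>0$, there are $0<\vartheta<1$ and $c>0$ such that the following holds for large $T$. Put $m=\vartheta T$, and suppose that $\|k\|\leq e^{cT}$ and $T/2\leq\sigma\leq T$. If the $e^{-m}$-neighbourhood of $\Acal\subset X$ has measure at most $e^{-\beta m}$, then
\[
\P(z_\sigma\in\Acal)\leq e^{-cT}.
\]
\end{prop}

\subsection{Conditioning}\label{sec:cond}
In Sections~\ref{sec:mono} and~\ref{sec:smooth}, we work along a sequence of data with $T\to\infty$ and $\|k\|\leq e^{o(T)}$. We are given a set $\Tcal\subset[\delta T/4,T]$ of boundedly many times, and an event $E$ with $\P(E)\geq e^{-o(T)}$. We assume that on $E$, for every $\sigma\in\Tcal$,
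\begin{equation}\label{eq:E}
A_{r(\sigma)}\text{ is constant}\qquad\text{and}\qquad\lambda(z_\sigma)\geq e^{-o(T)}.
\end{equation}
All entropies refer to $\P_E=\P(\,\cdot\mid E)$. All step lengths $\tau$ and scales $m$ are comparable to $T$, so the partitions above are defined wherever we need them. Terms $o(T)$ may depend on all parameters which are fixed along the sequence.

Consider a step between times $\sigma<\sigma'$ in $\Tcal$. Let $\pi=\omega^{r(\sigma)}$ be the past, and let $w$ be the word of the step. By \eqref{eq:E}, the vector $Y$ in \eqref{eq:step} is a function of $w$. Under $\P$, the law $\P_w$ of $w$ given $\pi$ is the same for all pasts occurring in $E$.

The Kullback--Leibler divergence of $\P_E$ from $\P$ equals $-\log\P(E)=o(T)$. By the chain rule,
\begin{equation}\label{eq:KL}
\E_E\,\mathrm{KL}\big(\P_E(w\in\cdot\mid\pi)\,\|\,\P_w\big)=o(T),\qquad\text{and so}\qquad I(\pi;w)=o(T).
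\end{equation}

We shall use \textbf{copies} $w_1=w,w_2,\dots,w_K$, where $K$ is fixed. These are independent given $\pi$, and each has the conditional law of $w$. By \eqref{eq:KL},
\begin{equation}\label{eq:copies}
I(\pi;w_1,\dots,w_K)=o(T).
\end{equation}
Their joint law also has divergence $o(T)$ from $\P_w^{\otimes K}$. Consequently, an event with $\P_w^{\otimes K}$-probability at most $e^{-\e T}$, for a fixed $\e>0$, has probability $o(1)$ for the copies.

\section{Almost Monotonicity of Entropy}\label{sec:mono}

Fix an integer $M\geq4W$. Call a step $[\sigma,\sigma+\tau]$ \textbf{regular} if $\sigma\geq4M\tau$ and no $t_i$ lies in $(\sigma-2M\tau,\sigma+\tau)$.

\begin{prop}\label{prop:mono}
Suppose that $\sigma_j=\sigma_0+j\tau\in\Tcal$ for $0\leq j\leq N$, and that these $N$ steps are regular, with words $w^{(1)},\dots,w^{(N)}$. Then, for $m\geq2M\tau$,
\[
H(z_{\sigma_N};m)\geq H(z_{\sigma_0};m)+\sum_{j=1}^NI\big(w^{(j)};\Pcal_m(z_{\sigma_j})\big)-O\Big(M\tau+\frac{N\tau}{M}\Big)-o(T).
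\]
The implicit constant depends only on $n$.
\end{prop}

\subsection{A projection inequality}
All the steps have the same non-empty set of active indices $J=\{i:t_i\geq\sigma_N\}$. Put $\iota=|J|$, and let $F$ be the span of $e_{n+1}$ and the $e_i$ with $i\in J$. The diagonal part of each step is $h=a(\tau\one_J)\in\SL(F)$.

As a module over $\SL(F)$, the Lie algebra splits as $\mathfrak l=V_1\oplus\dots\oplus V_s$, where each summand is $F$, $F^*$, $\mathfrak{sl}(F)$ or trivial. On a summand $V$, the eigenvalues of $h$ are $e^{j\tau}$ with integers $|j|\leq W$. We call these integers the weights of $V$. Counted with multiplicity, they have mean zero.

For $Y\in\R^J$ and $\xi\in V$, let $\pi_{Y,j}\xi$ be the component of $u(Y)\xi$ in the sum of the weight spaces of weight $\geq j$. Let $p_j(V)$ be the dimension of this sum divided by $\dim V$.

\begin{lem}\label{lem:proj}
Let $Y_1,\dots,Y_{\iota+2}\in\R^J$ be bounded. Suppose that any $\iota+1$ of the vectors $(-Y_a,1)\in F$ have determinant at least $\epsilon$ in absolute value, where $0<\epsilon<1/2$. Then, for every random $\xi\in V$, every $j$ and every scale $\varrho$,
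\[
\frac1{\iota+2}\sum_aH(\pi_{Y_a,j}\xi;\varrho)\geq p_j(V)H(\xi;\varrho)-O(\log1/\epsilon).
\]
\end{lem}

\begin{proof}
We may assume $0<p_j(V)<1$. Let $\ell_a$ be the line spanned by $(-Y_a,1)$. These lines are the image of a standard projective frame under a matrix $g$ with $\|g^{\pm1}\|\leq\epsilon^{-O(1)}$. Thus each linear change of coordinates below costs $O(\log1/\epsilon)$. We use Han's inequality: if $V=U_1\oplus\dots\oplus U_N$, then $\sum_aH(\xi\bmod U_a)\geq(N-1)H(\xi)$. There are four cases.

If $V=F$, the kernel of $\pi_{Y_a,j}$ is $\ell_a$, and $p_j=\iota/(\iota+1)$. Any $\iota+1$ of the lines form a direct sum. Apply Han's inequality and average over the choices.

If $V=F^*$, the map $\pi_{Y_a,j}$ is evaluation on $\ell_a$, and $p_j=1/(\iota+1)$. Any $\iota+1$ of these evaluations determine $\xi$. Apply subadditivity and average.

If $V=\mathfrak{sl}(F)$ and $j>0$, the kernel is the stabilizer $\mathfrak p_a$ of $\ell_a$. It has codimension $\iota$, so $p_j=1/(\iota+2)$. A matrix preserving all the $\ell_a$ is scalar. Hence the $\iota+2$ projections determine $\xi$, and subadditivity applies.

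If $V=\mathfrak{sl}(F)$ and $j\leq0$, the kernel is the orthogonal complement $\mathfrak p_a^\perp$ for the trace form, and $p_j=(\iota+1)/(\iota+2)$. By the previous case, the spaces $\mathfrak p_a^\perp$ span $V$. They have dimension $\iota$ and $\dim V=\iota(\iota+2)$, so their sum is direct. Apply Han's inequality.
\end{proof}

\subsection{One step of the walk}
For $\ba\in\Z^s$, define
\[
B(\ba)=\{\xi\in\mathfrak l:\|\xi_i\|\leq e^{-m-a_i\tau}\text{ for }1\leq i\leq s\},
\]
where $\xi_i$ is the component of $\xi$ in $V_i$. When $\ba\in[-W,M+W]^s$, this is an $(m-W\tau)$-box.

\begin{lem}\label{lem:one}
There are real numbers $c_\bb$, indexed by $\bb\in\Z^s\cap[-W,W]^s$ and depending only on the modules $V_i$, such that
\[
\sum c_\bb=1,\qquad\sum c_\bb\bb=0,
\]
and the following holds. For each of our steps $[\sigma,\sigma+\tau]$, with word $w$, and each $\ba\in[0,M]^s$,
\[
H(z_{\sigma+\tau};B(\ba)\mid w)\geq\sum_\bb c_\bb\,H(z_\sigma;B(\ba+\bb))-o(T).
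\]
\end{lem}

\begin{proof}
Let $Y$ now denote the active part of the increment in \eqref{eq:step}, and put
\[
B_w=\Ad(u(-Y)h^{-1})B(\ba).
\]
The ratio between the axes of $B_w$ is $O(e^{(M+2W)\tau})$. By \eqref{eq:size} and regularity, the inactive part of the increment is $O(e^{-2M\tau})$. It therefore preserves $B_w$ up to a bounded factor. By (E2), the left side of the lemma equals $H(z_\sigma;B_w\mid w)+O(1)$.

Take $\iota+2$ copies of $w$, and let $\mathbf w$ be their tuple. Conditioning reduces entropy, so
\begin{equation}\label{eq:avg}
H(z_\sigma;B_w\mid w)\geq\frac1{\iota+2}\sum_aH(z_\sigma;B_{w_a}\mid\mathbf w).
\end{equation}

We first check the hypothesis of Lemma~\ref{lem:proj}. Under $\P_w$, the vector $Y$ is within $O(e^{-\tau})$ of the $J$-part of $e^{r(\sigma)}A_{r(\sigma)}x'$. A determinant of vectors $(-Y_a,1)$ is the product of the distances from each $Y_a$ to the affine span of the previous ones. By Lemma~\ref{lem:good}, for each fixed $\e>0$, it is smaller than $e^{-\e T}$ with exponentially small probability. By Section~\ref{sec:cond}, the copies satisfy the hypothesis with $\epsilon=e^{-o(T)}$ outside an event of probability $o(1)$. All the entropies in question differ from one another by $O(\tau)$, so this event costs $o(T)$.

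Fix $\mathbf w$ outside that event, and let $\mathcal E(\ba')$ be the entropy of $z_\sigma$ for $B(\ba')$ given this value of $\mathbf w$. By (E3), we may work with the coordinate $\xi\in\mathfrak l$, conditionally on a cell of $\Pcal_{m-W\tau}$. Write $[\xi_i]_j$ for the cell of $\xi_i$ of radius $e^{-m-(a_i+j)\tau}$, and use the same notation for its projections. Put
\[
\mathcal G_i=\big([\xi_1]_W,\dots,[\xi_{i-1}]_W,[\xi_i]_{-W},\dots,[\xi_s]_{-W}\big),\qquad
\ba^{i,j}=\ba+(W,\dots,W,j,-W,\dots,-W),
\]
where $j$ occupies the $i$-th position.

The cell of $\xi$ for $B_{w_a}$ and the family of all $[\pi_{Y_a,j}\xi_i]_j$, with $1\leq i\leq s$ and $|j|\leq W$, determine each other. Reveal first the members with $j=-W$, and then the others in the lexicographic order of $(i,j)$. Everything revealed before $(i,j)$ is determined by $\mathcal G_i$ and $[\xi_i]_{j-1}$. Hence the entropy for $B_{w_a}$ is at least
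\[
\mathcal E(\ba-W\one)+\sum_i\sum_{j>-W}H\big([\pi_{Y_a,j}\xi_i]_j\ \big|\ [\xi_i]_{j-1},\mathcal G_i\big)-O(1).
\]
Average over $a$ and apply Lemma~\ref{lem:proj} to the conditional laws. The $(i,j)$ term becomes at least
\[
p_j(V_i)\big(\mathcal E(\ba^{i,j})-\mathcal E(\ba^{i,j-1})\big)-o(T).
\]
Summation by parts gives the lower bound
\[
\mathcal E(\ba-W\one)+\sum_i\Big(\operatorname*{avg}_{j}\mathcal E(\ba^{i,j})-\mathcal E(\ba^{i,-W})\Big)-o(T),
\]
where the average runs over the weights of $V_i$ with multiplicity. This expression defines the $c_\bb$. They sum to $1$. Since the weights have mean zero, $\sum c_\bb\bb=-W\one+W\one=0$.

Finally, average over $\mathbf w$. By \eqref{eq:copies}, the mean of $\mathcal E(\ba')$ is $H(z_\sigma;B(\ba'))+o(T)$. The lemma now follows from \eqref{eq:avg}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mono}}
Fix a smooth bump function $\phi_0\geq0$ supported in $[0,1]$ and positive on $(0,1)$. Let $\phi$ be the probability vector on $\Z^s$ proportional to $\prod_i\phi_0(a_i/M)$, and put
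\[
\Phi_j=\sum_\ba\phi(\ba)H(z_{\sigma_j};B(\ba)).
\]
By (E1), for $\ba\in[-W,M+W]^s$,
\begin{equation}\label{eq:lip}
H(z_{\sigma_j};B(\ba))=H(z_{\sigma_j};m)+O(M\tau).
\end{equation}

Let $\phi'(\ba)=\sum_\bb c_\bb\phi(\ba-\bb)$. The two identities for $c_\bb$ and Taylor's formula give $\phi'-\phi=O(M^{-s-2})$. This difference is supported on $O(M^s)$ points and has sum zero. By \eqref{eq:lip}, replacing $\phi$ by $\phi'$ changes $\Phi_j$ by $O(\tau/M)$.

For $\ba\in[0,M]^s$, the partition $\Pcal_{B(\ba)}$ determines $\Pcal_m$. Therefore
\[
H(z_{\sigma_j};B(\ba))\geq H\big(z_{\sigma_j};B(\ba)\mid w^{(j)}\big)+I\big(w^{(j)};\Pcal_m(z_{\sigma_j})\big)-O(1).
\]
Apply Lemma~\ref{lem:one} and average against $\phi$. We obtain
\[
\Phi_j\geq\Phi_{j-1}+I\big(w^{(j)};\Pcal_m(z_{\sigma_j})\big)-O(\tau/M)-o(T).
\]
Sum over $j$, and use \eqref{eq:lip} at the two endpoints. \qed

\section{From Small Information to Large Entropy}\label{sec:smooth}

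In this section, $\sigma$, $\sigma+\tau/2$ and $\sigma+\tau$ belong to $\Tcal$, with $\sigma\geq3W\tau$ and $\sigma+\tau\leq t_n$. Thus all indices $1,\dots,n$ are active, and the step advances the depth by $\varrho=W\tau$.

Let $\pi$ be the past and $w$ the word of the step, and let $Y=Y(w)\in\R^n$ be the increment. By \eqref{eq:size}, the coordinate $Y_0$ is $O(e^{-2\varrho})$. It affects no entropy below by more than $O(1)$, so we omit it.

\begin{prop}\label{prop:smooth}
There is $0<c_2\leq1$, depending only on $n$, such that for every $\e>0$ there is $\e_1>0$ with the following property. Suppose that $z_\sigma$ satisfies \eqref{eq:dioph} on $E$, and that
\[
I\big(w;\Pcal_{m_1}(z_{\sigma+\tau})\big)\leq\e_1\tau\qquad\text{for some }m_1\geq2\varrho .
\]
Then, for $m=c_2\tau$,
\[
H(z_{\sigma+\tau/2};m)\geq Dm-\e\tau-o(T).
\]
\end{prop}

We first show that a sum of many copies of $Y$ is nearly uniform. The argument is adapted from Hochman \cite{Hoc}.

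\begin{lem}\label{lem:fill}
For every $\e>0$, there is $K$ such that $S=Y(w_1)+\dots+Y(w_K)$ satisfies
\[
H(S;\varrho\mid\pi)\geq n\varrho-\e\tau-o(T).
\]
\end{lem}

\begin{proof}
Take $p$ large with $e^p\in\N$, and put $K=e^{2p}$. For $1\leq j\leq\varrho/p-1$, let $Y^{(j)}$ be the contribution to $Y$ of the prefix of depth $r(\sigma)+jp$, and let
\[
\zeta=e^{jp}(Y-Y^{(j)}).
\]
The vector $\zeta$ is bounded. Up to $O(e^{-p})$, it is a function of the prefix and of the next block of depth $p$. Under $\P$ and given the prefix, its covariance is at least $2c\,\mathrm{Id}$, by (P1). Here $c>0$ is independent of $p$.

Call the prefix \emph{good} if, given it, the law of the next block under $\P_E$ has divergence at most $c'$ from its law under $\P$. Take $c'$ small and $p$ large. By Pinsker's inequality, the covariance of $\zeta$ under $\P_E$, given a good prefix, is at least $c\,\mathrm{Id}$. By the chain rule for divergence, the expected number of levels $j$ with a prefix that is not good is $o(T)$.

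Let $\mathcal F_j$ consist of $\pi$ and the level $j$ prefixes of the $K$ copies. Given $\mathcal F_j$, the vectors $\zeta_1,\dots,\zeta_K$ are independent and bounded, so their sum has variance $O(e^{2p})$. Hence
\[
H(S;(j-1)p\mid\mathcal F_j)=O(1).
\]
If all $K$ prefixes are good, the characteristic function of each $\zeta_a$ is at most $e^{-c\|\eta\|^2/4}$ in modulus for small $\eta$. By Esseen's inequality, their sum gives mass $O(K^{-n/2})$ to each unit ball. For such values of $\mathcal F_j$, the entropy of $S$ at scale $jp$ is at least $np-O(1)$. These constants do not depend on $p$.

Let $[S]_j$ be the cell of $S$ in the grid of side $e^{-jp}$. Conditioning reduces entropy, so
\[
H\big([S]_j\mid[S]_{j-1},\pi\big)\geq H\big([S]_j\mid\mathcal F_j\big)-H\big([S]_{j-1}\mid\mathcal F_j\big).
\]
Summing over $j$ gives $H(S;\varrho\mid\pi)\geq n\varrho-O(\varrho/p)-o(T)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
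Put $z=z_\sigma$ and $z'=u(Y)z=a(-\tau\one)z_{\sigma+\tau}$. Since $\|\Ad\,a(-\tau\one)\|\ll e^\varrho$, the cell $\Pcal_{m_1}(z_{\sigma+\tau})$ determines $\Pcal_\varrho(z')$. Thus
\begin{equation}\label{eq:info}
I(w;\Pcal_\varrho(z'))\leq\e_1\tau+O(1).
\end{equation}
Bounded translations change entropy at scale $\varrho$ by $O(1)$. With \eqref{eq:KL}, this gives $H(z';\varrho\mid w)=H(z;\varrho)+o(T)$. Hence
\begin{equation}\label{eq:growth}
-o(T)\leq H(z';\varrho)-H(z;\varrho)\leq\e_1\tau+o(T).
\end{equation}

\smallskip
\noindent\textbf{Step 1: Adding copies.} Let $Y_a=Y(w_a)$ and $S_j=Y_1+\dots+Y_j$. Apply \eqref{eq:submod} to
\[
U_1=\big(\Pcal_\varrho(u(S_{j-1})z),w_j\big),\qquad U_2=\big(\Pcal_\varrho(u(Y_j)z),w_1,\dots,w_{j-1}\big).
\]
The elements $u(\cdot)$ commute, so each of $U_1,U_2$ determines $\Pcal_\varrho(u(S_j)z)$. Together they determine $(\Pcal_\varrho(z),w_1,\dots,w_j)$. By \eqref{eq:KL}, this tuple has entropy at least $H(z;\varrho)+jH(w)-o(T)$. Therefore
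\[
H(u(S_j)z;\varrho)\leq H(u(S_{j-1})z;\varrho)+H(z';\varrho)-H(z;\varrho)+o(T).
\]
Let $K$ and $S=S_K$ be given by Lemma~\ref{lem:fill} for $\e/2$. By \eqref{eq:growth},
\begin{equation}\label{eq:KV}
H(u(S)z;\varrho)\leq H(z;\varrho)+K\e_1\tau+o(T).
\end{equation}

\smallskip
\noindent\textbf{Step 2: Adding a uniform variable.} Let $V$ be uniform on $[0,1]^n$ and independent of everything else. Write $[\cdot]$ for cells at scale $\varrho$, and apply \eqref{eq:submod} to
\[
U_1=\big(\Pcal_\varrho(u(S)z),[V]\big),\qquad U_2=\big(\Pcal_\varrho(z),[V+S]\big).
\]
Each determines $\Pcal_\varrho(u(V+S)z)$, and together they determine $(\Pcal_\varrho(z),[S],[V])$. Since $H([V+S])\leq n\varrho+O(1)$, we get
\[
H(u(V+S)z;\varrho)\leq H(u(S)z;\varrho)+n\varrho-H(S;\varrho\mid\pi)+O(1).
\]
Conditioning on $w_2,\dots,w_K$ and using \eqref{eq:copies} shows that the left side is at least $H(u(V)z';\varrho)-o(T)$.

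Let $C=\Pcal_\varrho(u(V)z')$. Combining the above with \eqref{eq:growth}, \eqref{eq:KV} and Lemma~\ref{lem:fill}, we obtain
\begin{equation}\label{eq:IV}
I(V;C)=H(u(V)z';\varrho)-H(z';\varrho)+O(1)\leq(K\e_1+\e/2)\tau+o(T).
\end{equation}

\smallskip
\noindent\textbf{Step 3: Expanding.} Let $h=a(\frac\tau2\one)$. In each cell $C$ which occurs, mark one value $y_C$ of $u(V)z'$, and define
\[
Z(V,C)=\Pcal_m(hu(-V)y_C).
\]
Since $m\leq\varrho/2$, the variables $Z(V,C)$ and $\Pcal_m(hz')$ determine each other.

Each $y_C$ is a translate of a value of $z$ by a bounded element of $\SL_{n+1}(\R)$. So Theorem~\ref{thm:kim} applies to it. Use as test function a bump majorizing a cell $P$ of $\Pcal_m$ with $\lambda\geq e^{-o(T)}$. If $c_2$ is small, this gives
\[
\mathrm{Leb}\{v\in[0,1]^n:hu(-v)y_C\in P\}\ll e^{-Dm}.
\]
Thus, if $V$ and $C$ were independent, each value of $Z(V,C)$ would have probability $O(e^{-Dm})$. Divergence does not increase under the map $Z$, so
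\[
I(V;C)\geq Dm-H(Z(V,C))-O(1)=Dm-H(hz';m)-O(1).
\]

Finally, $z_{\sigma+\tau/2}$ is a translate of $hz'$ by a bounded element which depends only on $w$. By \eqref{eq:info},
\[
H(z_{\sigma+\tau/2};m)\geq H(hz';m\mid w)-O(1)\geq H(hz';m)-\e_1\tau-O(1).
\]
Together with \eqref{eq:IV}, this proves the proposition with $\e_1=\e/(2K+2)$.
\end{proof}

\section{Effective Equidistribution of Fractal Measures}\label{sec:equi}

We first check that the Diophantine condition \eqref{eq:dioph} rarely fails.

\begin{lem}\label{lem:dioph}
Suppose that $3W\tau\leq\sigma\leq t_n$ and $\|k\|\leq e^{\sigma/2}$. Then $z_\sigma$ fails \eqref{eq:dioph} with probability $O(e^{-\gamma\kappa\tau/n})$.
\end{lem}

\begin{proof}
We may assume $k\neq0$. By Lemma~\ref{lem:nondiv}, we may also assume $\lambda(z_\sigma)\geq e^{-\kappa\tau/n}$, so that $\|g\|\ll e^{\kappa\tau}$. If \eqref{eq:dioph} fails, the lattice $z_\sigma\subset\R^{n+2}$ contains a vector $(\xi,v)$ with
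\[
|\xi|<e^{-\kappa_0\tau},\qquad 0<\|v\|\ll e^{2\kappa\tau}.
\]
Put $s=4\kappa\tau=\kappa_0\tau/(2W)$. The matrix $\mathrm{diag}(e^{Ws},e^{-s},\dots,e^{-s})$ maps this vector to one of length $O(e^{-2\kappa\tau})$. The resulting lattice is a bounded translate of
\[
a(Ws,\sigma-s,\dots,\sigma-s)\,u(\Pi x)\,\Z^{n+2}.
\]
Apply Lemma~\ref{lem:nondiv} to the latter.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}
We choose the parameters in the following order.
\begin{enumerate}
\item Let $\e_1$ be given by Proposition~\ref{prop:smooth} for $\e=\beta c_2/2$.
\item Take $M_1$ large in terms of $\e_1$ and $n$. Put $\tau_1=\delta T/(4M_1^2)$ and $m=c_2\tau_1$. This defines $\vartheta=m/T$.
\item Take $M_2$ large in terms of $\beta$ and $\vartheta$. Then take $\tau_2=\tau_1/(2N_2)$, with $N_2\in\N$ large in terms of all previous choices.
\end{enumerate}

Suppose that no $c>0$ works. Then there is a sequence of data with $T\to\infty$, $\|k\|\leq e^{o(T)}$ and $\P(z_\sigma\in\Acal)\geq e^{-o(T)}$. Let
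\[
\Tcal=\{\sigma\}\cup\big(\tau_2\Z\cap[\delta T/4,\sigma]\big).
\]
By (P2) and Lemmas~\ref{lem:nondiv} and~\ref{lem:dioph}, the event $\{z_\sigma\in\Acal\}$ contains an event $E$ as in Section~\ref{sec:cond}. Moreover, we can arrange that on $E$, condition \eqref{eq:dioph} holds with $\tau=\tau_1$ at all times in $\Tcal\cap[\delta T/4,\delta T/2]$.

Cut $[\delta T/4,\delta T/2]$ into $M_1^2$ steps of length $\tau_1$. They are regular for $M=M_1$. Apply Proposition~\ref{prop:mono} at the scale $m_1=2M_1\tau_1$. Entropies at this scale lie in $[0,Dm_1+O(1)]$, so the $M_1^2$ information terms have sum $O(M_1\tau_1)+o(T)$. One of them is therefore at most $\e_1\tau_1$. Proposition~\ref{prop:smooth} now gives a time $\sigma_0\in\Tcal$ with $\sigma_0\leq T/2$ and
\[
H(z_{\sigma_0};m)\geq Dm-\beta m/2-o(T).
\]

Next, move from $\sigma_0$ to $\sigma$ through consecutive times of $\Tcal$. All but $O(M_2)$ of these steps have length $\tau_2$ and are regular for $M=M_2$. They form at most $n+1$ runs, and we apply Proposition~\ref{prop:mono} to each run at scale $m$.

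Each remaining step is given by a matrix whose adjoint action has norm $e^{O(\tau_2)}$. Conditioning on its word and using \eqref{eq:KL}, we see that it loses at most $O(\tau_2)+o(T)$ in entropy. The total loss is therefore
\[
O(M_2\tau_2+T/M_2)+o(T)\leq\beta m/4+o(T).
\]
Hence $H(z_\sigma;m)\geq(D-3\beta/4)m-o(T)$.

On the other hand, $z_\sigma\in\Acal$ on $E$, and only $O(e^{(D-\beta)m})$ cells of $\Pcal_m$ meet $\Acal$. So $H(z_\sigma;m)\leq(D-\beta)m+O(1)$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:B}}
We prove a conditional version, which we need for the divergence part.

\begin{theorem}\label{thm:cond}
Under the hypotheses of Theorem~\ref{thm:B},
\[
\E\,\Big|\,\E\big[f(a(t)u(\Pi x)\Gamma)\bigm|\omega^T\big]-\int f\,dm_X\Big|\ll\Scal(f)e^{-cT}.
\]
\end{theorem}

\begin{proof}
Assume that $\int f\,dm_X=0$, $\Scal(f)\leq1$, and $T$ is large. Let $c_1=\frac14\min(\gamma,c_0,1)$, and apply Proposition~\ref{prop:main} with $\beta=c_1/(n+2)$. Put $\tau=m/(n+2)$ and $\sigma=T-\tau$. Then $r(\sigma)\geq2\sigma\geq T$, so it suffices to condition on $\omega^{r(\sigma)}$.

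By (P1) and \eqref{eq:step}, this conditional expectation equals $F_A(z_\sigma)$, where $A=A_{r(\sigma)}$ and
\[
F_A(z)=\int f\big(a(t-t(\sigma))\,u(Y(A,x'))\,z\big)\,d\mu(x').
\]
The function $F_A$ has Lipschitz constant $O(e^{W\tau})$.

Expanding the square, $\|F_A\|_2^2$ is the average of $\langle f\circ u(Y''),f\rangle$. Here $Y''$ is the difference of two independent increments, conjugated by $a(t-t(\sigma))$. Its first coordinate is expanded by at least $e^{2\tau}$. By Lemma~\ref{lem:good}, $|Y''_1|\geq e^\tau$ outside an event of probability $O(e^{-\gamma\tau})$.

The coordinate $Y''_0$, if present, is $O(\|k\|e^{n\tau-\sigma})$. Since $m\leq\delta T/(4M_1^2)$, this is $O(e^{-\tau})$ when $c$ is small. Hence \eqref{eq:mix} gives
\[
\|F_A\|_2^2\ll e^{-4c_1\tau}.
\]

Let $\Acal=\bigcup_A\{|F_A|>2e^{-c_1\tau}\}$. Its $e^{-m}$-neighbourhood lies in $\bigcup_A\{|F_A|>e^{-c_1\tau}\}$. By Chebyshev's inequality and (P2), the latter set has measure at most
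\[
T^{O(1)}e^{-2c_1\tau}\leq e^{-\beta m}.
\]
Proposition~\ref{prop:main} now gives $\E|F_A(z_\sigma)|\leq2e^{-c_1\tau}+e^{-cT}$.
\end{proof}

\section{The Convergence Theorem}\label{sec:conv}

The following estimate is uniform on the closed cone.

\begin{prop}\label{prop:count}
There is $c>0$ such that, for all $t\in\R_{\geq0}^d$ and $\eta>0$,
\[
\mu\big\{x:\ \exists\,q\in\N,\ q\leq\eta e^{|t|},\ \nz{qx_i}\leq e^{-t_i}\text{ for all }i\big\}\ll\eta+e^{-c|t|}.
\]
\end{prop}

\begin{proof}
Order the coordinates so that $T=t_1\geq\dots\geq t_d$. Put $\delta_1=1$. Given $\delta_n$, let $c(\delta_n)$ be the exponent in Theorem~\ref{thm:B}, and take $\delta_{n+1}>0$ much smaller than both $\delta_n$ and $c(\delta_n)$.

Let $n\leq d$ be the largest index such that $t_i\geq\delta_iT$ for all $i\leq n$. Put
\[
\epsilon=e^{-\delta_{n+1}T},\qquad t'=(t_1,\dots,t_n),\qquad R=e^{t_{n+1}+\dots+t_d}\leq\epsilon^{-d}.
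\]
We may assume $\epsilon\leq\eta\leq1$. Let $\Lambda=a(t')u(x_1,\dots,x_n)\Z^{n+1}$. A vector $v\in\Lambda$ has last coordinate $q(v)e^{-|t'|}$ with $q(v)\in\Z$.

Choose the following non-negative functions.
\begin{itemize}
\item A smooth $F$ on $\R^{n+1}$ which is at least $1$ on $[-1,1]^n\times[0,\eta R]$. We require $\int F\ll\eta R$, and that its support and its derivatives up to order $l$ have size $\epsilon^{-O(1)}$.
\item For each $j>n$, a multiple $G_j$ of a Fej\'er kernel which is at least $1$ on $\{\nz{y}\leq e^{-t_j}\}$. We require degree at most $e^{t_j}$ and Fourier coefficients $O(e^{-t_j})$.
\item A smooth cutoff $\chi\leq1$ on $X_n$ with $\Scal(\chi)\ll1$, equal to $1$ on $\{\lambda\geq\epsilon\}$ and to $0$ on $\{\lambda\leq\epsilon/2\}$.
\end{itemize}
The indicator of our event is at most
\[
\one_{\lambda(\Lambda)<\epsilon}+\chi(\Lambda)\sum_{v\in\Lambda\setminus0}F(v)\prod_{j>n}G_j(q(v)x_j).
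\]
By Lemma~\ref{lem:nondiv}, the first term has mean $O(\epsilon^\gamma)$.

Expand the product in a Fourier series. There are $O(R)$ frequencies $k$, each of norm $O(\epsilon^{-1})$, and each coefficient is $O(R^{-1})$. The frequency $k$ contributes $f_k(a(t')u(\Pi x)\Gamma)$, where
\[
f_0(\Lambda)=\chi(\Lambda)\sum_{v\neq0}F(v),\qquad f_k(\Lambda,\theta)=\chi(\Lambda)\sum_{v\neq0}F(v)e^{2\pi i\theta(v)}\quad(k\neq0).
\]
Indeed, $\theta(v)=q(v)\,k\cdot x$ at this point of $\widehat X_n$.

All these functions satisfy $\Scal(f_k)\leq\epsilon^{-O(1)}$. Siegel's formula \cite{Sie} gives $\int f_0\leq\int F\ll\eta R$. For $k\neq0$, integration over $\theta$ gives $\int f_k=0$. By Theorem~\ref{thm:B}, the event has measure
\[
\ll\epsilon^\gamma+\eta+\epsilon^{-O(1)}e^{-c(\delta_n)T}.
\]
The choice of $\delta_{n+1}$ completes the proof.
\end{proof}

\begin{proof}[Proof of the convergence part of Theorem~\ref{thm:A}]
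Replacing $\psi$ by $\max(\psi(q),q^{-2})$, we may assume $\psi(q)\geq q^{-2}$. Convergence and monotonicity give $\psi(q)\leq1/q$ for large $q$.

Suppose that $2^j\leq q<2^{j+1}$, with $j$ large, and that $\prod_i\nz{qx_i}<\psi(q)$. Then there is $t\in\Z_{\geq0}^d$ such that
\[
|t|=\lfloor-\log\psi(2^j)\rfloor-d\qquad\text{and}\qquad\nz{qx_i}\leq e^{-t_i}\text{ for all }i.
\]
Here $|t|\asymp j$, so there are $O(j^{d-1})$ choices of $t$. Apply Proposition~\ref{prop:count} with $\eta=2^{j+1}e^{-|t|}$. The set of $x$ admitting such a $q$ has measure
\[
\ll j^{d-1}\big(2^j\psi(2^j)+e^{-c'j}\big)
\]
for some $c'>0$. By Cauchy condensation, these bounds are summable in $j$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{The Divergence Theorem}\label{sec:div}

We now prove the divergence part of Theorem~\ref{thm:A}. It uses only a narrow cone of weights around the diagonal.

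By monotonicity, the series still diverges when $\psi$ is replaced by $\min(\psi(q),1/q)$. So we assume $\psi(q)\leq1/q$. Put
\[
\varphi_j=2^j\psi(2^{j+1}),\qquad\mathcal J=\{j:\varphi_j\geq j^{-d-1}\}.
\]
Then $\sum_{j\in\mathcal J}j^{d-1}\varphi_j=\infty$.

\subsection{The targets}
Fix a small $\e>0$. For large $N$, consider the disjoint boxes
\[
\prod_{i=1}^d[2^{-s_i-1},2^{-s_i})\times[2^j,2^{j+1})\subset\R^{d+1},
\]
indexed by $j\in\mathcal J\cap[N,(1+\e)N)$ and by the vectors $s\in\Z^d$ satisfying
\[
|s|=\lceil-\log_2\psi(2^{j+1})\rceil,\qquad|s_i-N/d|\leq3\e N .
\]
Let $\Rcal_N$ be their union. If $u(x)\Z^{d+1}$ meets $\Rcal_N$, then $\prod_i\nz{qx_i}<\psi(q)$ for some $q\geq2^N$.

Let $\Rcal_N^-$ be the union of the concentric boxes of half the size, and let $V_N$ be its volume. We have $|s|=j+O(\log j)$, so each $j$ admits $\gg_\e j^{d-1}$ vectors $s$. Each box has volume $\asymp\varphi_j$. Hence
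\begin{equation}\label{eq:vol}
V_N\gg_\e\sum_{j\in\mathcal J\cap[N,(1+\e)N)}j^{d-1}\varphi_j .
\end{equation}

Define $T$ by $e^T=2^{N/d}$, and put $a=a(T\one)$. All coordinates and side lengths of the boxes of $a\Rcal_N$ lie between $e^{-O(\e T)}$ and $e^{O(\e T)}$. Convolve the indicator of
\[
\{\Lambda\in X_d:\Lambda\cap a\Rcal_N^-\neq\emptyset\}
\]
with a smooth probability density on a ball of radius $e^{-C\e T}$ about the identity, where $C$ is large. This gives $0\leq f_N\leq1$ with $\Scal(f_N)\leq e^{O(\e T)}$. Every lattice within distance $e^{-C\e T}$ of the support of $f_N$ meets $a\Rcal_N$.

By the formulas of Siegel and Rogers \cite{Sie,Rog}, the number of points of a random lattice in $a\Rcal_N^-$ has mean $V_N$ and second moment $V_N^2+O(V_N)$. Here we use $d+1\geq3$. By Cauchy--Schwarz,
\begin{equation}\label{eq:mass}
\int f_N\,dm_{X_d}\gg\min(V_N,1).
\end{equation}

\subsection{Conditional Borel--Cantelli}
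Let $r=2(d+1)T$, and define the event
\[
U_N=\{f_N(a\,u(x^r)\Z^{d+1})>0\}.
\]
It depends only on $\omega^r$. The lattices $a\,u(x^r)\Z^{d+1}$ and $a\,u(x)\Z^{d+1}$ are within $O(e^{-(d+1)T})$ of each other. So on $U_N$, the lattice $u(x)\Z^{d+1}$ meets $\Rcal_N$.

Apply Theorem~\ref{thm:cond} with $n=d$, $k=0$ and $\delta=1$. If $\e$ is small in terms of $c$, then \eqref{eq:mass} gives
\begin{equation}\label{eq:condprob}
\P(U_N\mid\omega^T)\geq c'\min(V_N,1)-\mathrm{Err}_N,\qquad\E\,|\mathrm{Err}_N|\ll e^{-cT/2},
\end{equation}
for some $c'>0$.

Let $N$ run through the numbers $(1+\e)^i$. By \eqref{eq:vol}, $\sum_N\min(V_N,1)=\infty$. Choose $i_0$ with $(1+\e)^{i_0}\geq2(d+1)$, and restrict $i$ to a residue class modulo $i_0$ on which this sum still diverges. Then each $U_N$ is measurable with respect to the prefix $\omega^T$ attached to the next value of $N$.

By \eqref{eq:condprob}, the conditional probabilities $\P(U_N\mid\omega^T)$ have infinite sum almost surely. L\'evy's extension of the Borel--Cantelli lemma shows that, almost surely, infinitely many of the $U_N$ occur. Hence $\mu(W^\times(\psi))=1$, and Theorem~\ref{thm:A} is proved. \qed

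\begin{thebibliography}{DFSU18}

\bibitem[AG26]{AG} G.~Aggarwal and A.~Gorodnik, \emph{Cone upgrade for effective equidistribution and weighted Khintchine--Schmidt theorem on fractals}, arXiv:2609.04953.

\bibitem[BH24]{BH1} T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem[BH25]{BH2} T.~B\'enard and W.~He, \emph{Effective equidistribution of random walks on simple homogeneous spaces}, arXiv:2511.13512.

\bibitem[BHZ24]{BHZ1} T.~B\'enard, W.~He and H.~Zhang, \emph{Khintchine dichotomy for self-similar measures}, arXiv:2409.08061.

\bibitem[BHZ25]{BHZ2} T.~B\'enard, W.~He and H.~Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\R^d$}, arXiv:2508.09076.

\bibitem[BDY26]{BDY} V.~Beresnevich, S.~Datta and L.~Yang, \emph{Weighted Diophantine approximation on manifolds}, arXiv:2602.11045.

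\bibitem[CYa24]{CYa} S.~Chow and L.~Yang, \emph{Effective equidistribution for multiplicative Diophantine approximation on lines}, Invent. Math. 235 (2024).

\bibitem[CYu24]{CYu} S.~Chow and H.~Yu, \emph{Simultaneous and multiplicative Diophantine approximation on missing-digit fractals}, preprint, 2024.

\bibitem[DFSU18]{DFSU} T.~Das, L.~Fishman, D.~Simmons and M.~Urba\'nski, \emph{Extremality and dynamically defined measures, part I}, Selecta Math. 24 (2018).

\bibitem[Gal62]{Gal} P.~Gallagher, \emph{Metric simultaneous Diophantine approximation}, J. London Math. Soc. 37 (1962).

\bibitem[Hoc14]{Hoc} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem[HT92]{HT} R.~Howe and E.-C.~Tan, \emph{Non-abelian harmonic analysis}, Springer, 1992.

\bibitem[KV83]{KV} V.~Kaimanovich and A.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

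\bibitem[KL23]{KL} O.~Khalil and M.~Luethi, \emph{Random walks, spectral gaps, and Khintchine's theorem on fractals}, Invent. Math. 232 (2023).

\bibitem[KhLW25]{KLW2} O.~Khalil, M.~Luethi and B.~Weiss, \emph{Measure rigidity and equidistribution for fractal carpets}, preprint, 2025.

\bibitem[Kim24]{Kim} W.~Kim, \emph{Effective equidistribution of expanding translates in the space of affine lattices}, Duke Math. J. 173 (2024).

\bibitem[KLW04]{KLW} D.~Kleinbock, E.~Lindenstrauss and B.~Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. 10 (2004).

\bibitem[KM99]{KM} D.~Kleinbock and G.~Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem[KT07]{KT} D.~Kleinbock and G.~Tomanov, \emph{Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation}, Comment. Math. Helv. 82 (2007).

\bibitem[LMP99]{LMP} E.~Lindenstrauss, D.~Meiri and Y.~Peres, \emph{Entropy of convolutions on the circle}, Ann. of Math. 149 (1999).

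\bibitem[Mah84]{Mah} K.~Mahler, \emph{Some suggestions for further research}, Bull. Austral. Math. Soc. 29 (1984).

\bibitem[Rog55]{Rog} C.~A.~Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955).

\bibitem[Sie45]{Sie} C.~L.~Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945).

\bibitem[SW19]{SW} D.~Simmons and B.~Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. 216 (2019).

\bibitem[Str15]{Str} A.~Str\"ombergsson, \emph{An effective Ratner equidistribution result for $\SL(2,\R)\ltimes\R^2$}, Duke Math. J. 164 (2015).

\bibitem[Zha26]{Zha} H.~Zhang, \emph{On effective equidistribution for product-type self-affine measures}, arXiv:2610.22001.

\end{thebibliography}

\end{document}
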